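# Griffiths inequalities for quantum antiferromagnets and the absence of valence-bond solids

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that in the half-filled Hubbard model on a bipartite graph, and in the unfrustrated Heisenberg model with arbitrary spins, the truncated correlation of any two local gauge-invariant observables is bounded by the staggered spin correlation. The bound holds at every coupling and temperature, including zero temperature. It follows that valence-bond order and first-order Mott transitions are impossible without Néel order, and that the first excited level above a unique ground state contains a triplet. This removes the dimerized alternative from the Lieb–Schultz–Mattis–Affleck theorem. The Heisenberg chain of every half-integer spin has gapless triplet excitations, does not dimerize, and has slowly decaying correlations, as Haldane predicted.

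## 1 Introduction

Much of what is known about the Ising ferromagnet rests on correlation inequalities. Write $\sigma_A=\prod_{x\in A}\sigma_x$ and $\langle f;g\rangle=\langle fg\rangle-\langle f\rangle\langle g\rangle$. Two basic examples are the following.

- Griffiths' inequalities [Gr]:
$$\langle\sigma_A\rangle\ge0,\qquad \langle\sigma_A;\sigma_B\rangle\ge0.$$
- Lebowitz's bound [Le]:
$$\langle\sigma_A;\sigma_B\rangle\le C\sum_{x\in A,\,y\in B}\langle\sigma_x;\sigma_y\rangle. \tag{1.1}$$

By (1.1), the two-point function controls every kind of order. It also controls the mass gap [Si1].

Miyao [M1] derived Griffiths inequalities for several quantum models, including the Hubbard model, from operator inequalities. He left the Heisenberg model open. There the second Griffiths inequality fails in its literal form [HS].

The lack of a bound like (1.1) matters for quantum antiferromagnets, because a competing order is available. The spins could pair into singlets that break translation invariance, forming a *valence-bond solid*. The theorem of Lieb, Schultz, Mattis and Affleck [LSM, AL] says that a half-integer spin chain is gapless *or* has degenerate ground states. Aizenman and Nachtergaele [AN] showed that its correlations decay slowly *or* translation invariance is broken. Haldane [Ha] predicted the first alternative. For spin $1/2$ one has the Bethe ansatz, but for spin $3/2$ and higher we know of no earlier proof. Hastings' theorem in higher dimensions [Has] leaves a similar alternative.

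This paper has two aims:

- (a) to prove the analogue of (1.1) for the Hubbard and Heisenberg models;
- (b) to use it to rule out these competing possibilities.

Let $\eta_x=\pm1$ be the sublattice sign and $B(s)=e^{-sH}Be^{sH}$. Our main inequality (Theorems 3.1 and 4.1) is
$$|\langle A;B(s)\rangle|\le C\,\|A\|\,\|B\|\sum_{x\in X,\,y\in Y}\eta_x\eta_y\big\langle S^{(2)}_xS^{(2)}_y(s)\big\rangle \tag{1.2}$$
for all gauge-invariant observables $A$, $B$ supported in $X$, $Y$. The constant does not depend on the volume, the couplings or the temperature. We draw four consequences.

1. **No valence-bond solid without Néel order.** In any dimension, spontaneous bond order is at most a constant times the spontaneous staggered magnetization (Theorem 5.1).
2. **No first-order Mott transition in the paramagnetic phase.** In two dimensions this covers all positive temperatures (Corollary 5.3). Cluster dynamical mean-field theory predicts such a transition on the square lattice [PHK], and later numerical work disputed it [Sch].
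3. **The spectral gap is the spin gap** (Theorem 6.1). Hence the half-filled Hubbard model on long helical tori has no spin gap, for any $U\ge0$ and in any dimension (Theorem 6.2).
4. **Half-integer chains are gapless and do not dimerize** (Theorem 6.3).

The proof starts from the Lee–Yang property. It is due to Asano [As] and to Suzuki and Fisher [SF] for the Heisenberg model, and to Rayudu, Misawa, Zhao and Takahashi [RMZT] for the Hubbard model. It has been used to obtain analyticity in a *nonzero* field [M2]. Stable polynomials also enter the recent proof of spontaneous magnetization in the Heisenberg ferromagnet [OA].

We need a multi-time version with enough sources to generate all local observables, and we prove it here. That proof combines an indefinite Hermitian form, as in work on the sign problem [WL], with the Lieb–Sokal lemma [LS]. The new step is to extract from it a three-point inequality that remains valid at *zero* field. We use this as a differential inequality, and it integrates to (1.2). The conclusion resembles Weingarten's mass inequalities in QCD [We], but it also covers neutral observables such as bond energies.

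Section 2 contains the general theory. Sections 3 and 4 verify its conditions for the two models. Section 5 treats bond order and first-order transitions, and Section 6 treats the spin gap. Section 7 says what remains open. Appendix A lists the facts about stable polynomials that we use.

## 2 General theory

### 2.1 Two- and three-point inequalities

Let $H$ be a self-adjoint operator on a finite-dimensional Hilbert space, and let $\langle A\rangle=\mathrm{Tr}[Ae^{-\beta H}]/\mathrm{Tr}\,e^{-\beta H}$. In a product $A_1(s_1)\cdots A_n(s_n)$ we always have $s_1\le\dots\le s_n\le s_1+\beta$. Hölder's inequality for trace norms gives
$$|\langle A_1(s_1)\cdots A_n(s_n)\rangle|\le\|A_1\|\cdots\|A_n\|. \tag{2.1}$$

The case $\beta=\infty$ means the limit with the times held fixed. If $P_E$ is the spectral projection of $H-\inf\mathrm{spec}(H)$ at $E$, then $\langle A\rangle=\mathrm{Tr}[P_0A]/\mathrm{Tr}P_0$ at $\beta=\infty$. All inequalities below pass to this limit.

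**Definition 2.1.** A polynomial with real coefficients is *stable* if it has no zero with $\mathrm{Im}\,z_j>0$ for all $j$. ♦

We assume that a set $\mathfrak B$ of operators, called *sources*, has the following property.

**(S)** For all $b_1,\dots,b_n\in\mathfrak B$ and all ordered times, the polynomial
$$P(z)=\big\langle(1+z_1b_1(s_1))\cdots(1+z_nb_n(s_n))\big\rangle=\sum_{K\subseteq\{1,\dots,n\}}\langle b_K\rangle\prod_{k\in K}z_k$$
has real coefficients and is stable. Here $b_K$ is the ordered product of the $b_k(s_k)$, $k\in K$.

Multiplying sources by positive numbers does not affect (S). At real $z$ with $P(z)\ne0$, put
$$F=\log|P|,\qquad c_{ij}=-\partial_i\partial_jF\quad(i\ne j).$$
Thus $c_{ij}(0)=-\langle b_i(s_i);b_j(s_j)\rangle$ for $i<j$.

**Theorem 2.2 (Griffiths-type inequalities).** *Assume* (S). *For distinct $i,j,k$, and at every real $z$ with $P(z)\neq0$,*
$$c_{ij}\ge0,\qquad |\partial_kc_{ij}|\le2\sqrt{c_{ij}\,c_{ik}\,c_{jk}}. \tag{2.2}$$

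*Proof.* Let $\Delta=\partial_iP\,\partial_jP-P\,\partial_i\partial_jP$. Then $c_{ij}=\Delta/P^2$, and $\Delta\ge0$ on $\mathbb R^n$ by Proposition A.2. This is the first inequality.

For the second, translate and rescale so that $z=0$ and $P(0)=1$. Denote the derivatives of $P$ at $0$ by $a_i,a_{ij},a_{ijk}$, and let $\kappa=\partial_i\partial_j\partial_kF(0)=-\partial_kc_{ij}(0)$. Then
$$c_{ij}=a_ia_j-a_{ij},\qquad \kappa=a_{ijk}-a_{ij}a_k+a_ic_{jk}+a_jc_{ik}.$$
On the line $z=we_k$ we have $P=Z:=1+a_kw$ and
$$\partial_iP=a_iZ-c_{ik}w,\qquad \partial_jP=a_jZ-c_{jk}w,\qquad \partial_i\partial_jP=a_{ij}Z+(a_{ijk}-a_{ij}a_k)w.$$
Therefore
$$0\le\Delta=c_{ij}Z^2-\kappa Zw+c_{ik}c_{jk}w^2\qquad(w\in\mathbb R).$$
The ratio $w/Z$ takes every real value with at most one exception. Hence $\kappa^2\le4c_{ij}c_{ik}c_{jk}$. □

The discriminant in this proof is Cayley's hyperdeterminant, written in cumulants as in [SZ].

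### 2.2 Domination by the two-point function

In this subsection $\|b_j\|\le1$, and $C$ denotes constants depending only on $n$. Let $\rho=1/(4n)$ and $D=[-\rho,\rho]^n$. By (2.1), the coefficients of $P$ have modulus at most $1$. So on $D$,
$$\tfrac12\le P\le\tfrac32,\qquad|\partial_iF|\le C,\qquad c_{ij}\le C. \tag{2.3}$$
For disjoint index sets $I,J$, write $c_{IJ}=\sum_{i\in I,\,j\in J}c_{ij}$.

**Lemma 2.3.** *If $z\in D$ vanishes outside $I\cup J$, then $c_{IJ}(z)\le C\,c_{IJ}(0)$.*

*Proof.* Let $k\in I$ and $j\in J$. For $i\in I\setminus\{k\}$, (2.2) and (2.3) give
$$|\partial_kc_{ij}|\le\sqrt{c_{ik}}\,(c_{ij}+c_{kj})\le C\,c_{IJ}.$$
Since $P^2c_{kj}$ does not depend on $z_k$, we also have $|\partial_kc_{kj}|=2|\partial_kF|\,c_{kj}\le Cc_{IJ}$. Thus $|\partial_kc_{IJ}|\le Cc_{IJ}$ on $D$. By symmetry the same holds for $k\in J$. Now apply Grönwall's inequality on the segment from $0$ to $z$. □

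**Theorem 2.4.** *Assume* (S).

(i) *If $I,J$ partition $\{1,\dots,n\}$, then*
$$|\langle b_{I\cup J}\rangle-\langle b_I\rangle\langle b_J\rangle|\le C\,c_{IJ}(0).$$

(ii) *Let $\{i\},\{j\},K$ partition $\{1,\dots,n\}$, and suppose $\langle b_i\rangle=\langle b_j\rangle=0$. Put $\alpha=c_{\{i\}K}(0)$ and $\alpha'=c_{\{j\}K}(0)$. Then*
$$|\langle b_{\{i,j\}\cup K}\rangle-\langle b_{\{i,j\}}\rangle\langle b_K\rangle|\le C\Big(\sqrt{c_{ij}(0)\,\alpha\alpha'}+\alpha\alpha'\Big).$$

*Proof.* A polynomial of degree at most one in each variable has coefficients bounded by $C$ times its maximum on the cube. We use this in both parts.

(i) For $z=(z_I,z_J)\in D$,
$$F(z_I,z_J)-F(z_I,0)-F(0,z_J)=-\sum_{i\in I,\,j\in J}z_iz_j\int_0^1\!\!\int_0^1c_{ij}(uz_I,vz_J)\,du\,dv.$$
By Lemma 2.3 and (2.3),
$$|P(z_I,z_J)-P(z_I,0)P(0,z_J)|\le Cc_{IJ}(0).$$
Take the coefficient of $z_1\cdots z_n$.

(ii) Let $z\in D$ vanish outside $K$, and let $k\in K$. By Lemma 2.3, $c_{ik}(z)\le C\alpha$ and $c_{jk}(z)\le C\alpha'$. Since $\partial_iF(0)=\partial_jF(0)=0$, integration gives $|\partial_iF(z)|\le C\alpha$ and $|\partial_jF(z)|\le C\alpha'$.

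By (2.2), $|\partial_k\sqrt{c_{ij}+\varepsilon}|\le C\sqrt{\alpha\alpha'}$ for every $\varepsilon>0$. Hence
$$|c_{ij}(z)-c_{ij}(0)|\le C\Big(\sqrt{c_{ij}(0)\alpha\alpha'}+\alpha\alpha'\Big).$$
These estimates bound the right side of the identity
$$\partial_i\partial_jP(z)-P(z)\,\partial_i\partial_jP(0)=P(z)\big[\partial_iF(z)\,\partial_jF(z)-c_{ij}(z)+c_{ij}(0)\big].$$
Take the coefficient of $\prod_{k\in K}z_k$ on the left. □

### 2.3 Local observables

Suppose now that the system lives on a finite set $\Lambda$, with signs $\eta_x=\pm1$, spin operators $\mathbf S_x=(S^{(1)}_x,S^{(2)}_x,S^{(3)}_x)$, and algebras of observables $\mathfrak A_X$ for $X\subseteq\Lambda$. Define
$$G(x,y;s)=\eta_x\eta_y\langle S^{(2)}_xS^{(2)}_y(s)\rangle,\qquad G(X,Y;s)=\sum_{x\in X,\,y\in Y}G(x,y;s).$$
For space-time points $\xi=(x,s)$ and $\xi'=(x',s')$, let $G(\xi,\xi')$ be the time-ordered version of $G$. The symbol $\mathcal T$ denotes time ordering.

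In this subsection and in Sections 3 and 4, $C$ depends only on the cardinalities of the supports involved and on the largest spin. We assume that there are sets $\mathfrak B_X\subseteq\mathfrak B$ of sources of norm at most $C$ with the following properties.

**(L.1)** Every $A\in\mathfrak A_X$ is a linear combination of at most $C$ products, each of at most $C$ elements of $\mathfrak B_X$, with coefficients bounded by $C\|A\|$. The empty product is allowed.

**(L.2)** The operators $b_x^+=\eta_xS_x^+$ and $b_x^-=-\eta_xS_x^-$ belong to $\mathfrak B_{\{x\}}$. For $b\in\mathfrak B_X$ and $b'\in\mathfrak B_Y$, we have $-\langle b;b'(s)\rangle\le C\,G(X,Y;s)$.

Note that $b_x^++b_x^-=2i\eta_xS^{(2)}_x$. By (S) its expectation is real, so $\langle S^{(2)}_x\rangle=0$. Consequently
$$4G(x,y;s)=-\sum_{\varepsilon,\varepsilon'=\pm}\langle b_x^\varepsilon;b_y^{\varepsilon'}(s)\rangle, \tag{2.4}$$
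and each of the four contributions on the right is nonnegative by Theorem 2.2.

**Theorem 2.5.** *Assume* (S), (L.1) *and* (L.2). *Then $G\ge0$, and for $A\in\mathfrak A_X$, $B\in\mathfrak A_Y$ and $0\le s\le\beta$,*
$$|\langle A;B(s)\rangle|\le C\|A\|\|B\|\,G(X,Y;s). \tag{2.5}$$
*Suppose in addition that $\langle b^\pm_x\rangle=0$ for all $x$, and that $A\in\mathfrak A_X$ has $\langle A\rangle=0$. Then*
$$|\langle\mathcal T\,b_x^+(s)\,b_{x'}^-(s')\,A(u)\rangle|\le C\|A\|\Big(\sqrt{G(\xi,\xi')\,G_1G_2}+G_1G_2\Big), \tag{2.6}$$
*where $G_1=\sum_{w\in X}G(\xi,(w,u))$ and $G_2=\sum_{w\in X}G((w,u),\xi')$.*

*Proof.* Expand $A$ and $B$ by (L.1) and normalize the sources. Apply Theorem 2.4 to each term, and bound each $c_{ij}(0)$ by (L.2). □

## 3 Hubbard model

### 3.1 Results

On the full fermionic Fock space over $\mathfrak h=\mathbb C^\Lambda\otimes\mathbb C^2$, let
$$H=-\sum_{x,y,\sigma}t_{xy}c^*_{x\sigma}c_{y\sigma}+\sum_xU_x(n_{x\uparrow}-\tfrac12)(n_{x\downarrow}-\tfrac12)-\sum_x\big(h_x^{(1)}S^{(1)}_x+h_x^{(3)}S^{(3)}_x\big). \tag{3.1}$$
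We assume that the matrix $t$ is Hermitian, that $t_{xy}=0$ whenever $\eta_x=\eta_y$, and that $U_x\ge0$. The fields are arbitrary real numbers. Let $\mathfrak A_X$ consist of the operators in the CAR algebra of $X$ that conserve the particle number.

**Theorem 3.1.** *The model* (3.1) *satisfies* (S), (L.1) *and* (L.2). *Hence* (2.5) *and* (2.6) *hold for all $\beta\in(0,\infty]$.*

**Remark 3.2.** For real $t$, the hole–particle transformation turns (3.1) into the attractive model, $h^{(3)}$ into a potential, and $G$ into the pair correlation. So in the attractive model the pair correlation dominates, at any filling. ♦

### 3.2 Proof of Theorem 3.1

For $v\in\mathfrak h$, let $c^*(v)=\sum_av_ac_a^*$ and $c(v)=c^*(v)^*$. Let $\Gamma$ and $d\Gamma$ denote second quantization. Recall that
$$\mathrm{Tr}\,\Gamma(M)=\det(1+M),\qquad \Gamma(1+|w\rangle\langle v|)=1+c^*(w)c(v).$$

Introduce the self-adjoint involution $\Theta=\eta\otimes\sigma^{(2)}$ on $\mathfrak h$, where $\sigma^{(2)}$ is the second Pauli matrix. The sources are
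$$b(v)=i\,c^*(\Theta v)c(v)-\tfrac i2\langle v,\Theta v\rangle,\qquad v\in\mathfrak h.$$
Call $v$ *null* if $\langle v,\Theta v\rangle=0$. The vectors $f\otimes{\downarrow}$ and $f\otimes{\uparrow}$ are null, and
$$b(f\otimes{\downarrow})=\sum_{x,y}\eta_xf_x\bar f_y\,c^*_{x\uparrow}c_{y\downarrow},\qquad b(f\otimes{\uparrow})=-\sum_{x,y}\eta_xf_x\bar f_y\,c^*_{x\downarrow}c_{y\uparrow}. \tag{3.2}$$
In particular, $b(\delta_x\otimes{\downarrow})=b_x^+$ and $b(\delta_x\otimes{\uparrow})=b_x^-$.

**Definition 3.3.** Let $\mathfrak S$ be the closure of the set of positive multiples of finite products of operators of two types:

- (a) $\Gamma(e^k)$, where $k=k^*$ and $k\Theta=-\Theta k$;
- (b) $1-\varepsilon\,b(v)b(v')$, where $\varepsilon\ge0$ and $v,v'$ are null. ♦

The set $\mathfrak S$ is closed under products. By the Lie–Trotter formula,
$$\exp\Big(d\Gamma(k)-\sum_m\lambda_mb(v_m)b(v'_m)\Big)\in\mathfrak S \tag{3.3}$$
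for $k$ as in (a), $\lambda_m\ge0$, and null vectors $v_m,v'_m$.

**Proposition 3.4.** *For $T_0,\dots,T_n\in\mathfrak S$ and arbitrary $v_1,\dots,v_n\in\mathfrak h$, the polynomial*
$$Q(z)=\mathrm{Tr}\big[T_0(1+z_1b(v_1))T_1\cdots(1+z_nb(v_n))T_n\big]$$
*has real coefficients and is stable or identically zero.*

*Proof.* **Step 1.** Suppose that all $v_j$ are null and that all $T_j$ are products of operators of type (a). Then $1+z_jb(v_j)=\Gamma(M_j)$, where $M_j=1+iz_j\Theta|v_j\rangle\langle v_j|$. We have
$$\det M_j=1,\qquad M_j^*\Theta M_j=\Theta-2\,\mathrm{Im}\,z_j\,|v_j\rangle\langle v_j|. \tag{3.4}$$
Also $\det e^k=1$ and $e^k\Theta e^k=\Theta$. Thus $Q(z)=\det(1+M)$, where $M$ is the corresponding product of matrices.

For real $z$, we have $M^*=\Theta M^{-1}\Theta$ and $\det M=1$. So $\overline{Q(z)}=\det(1+M^{-1})=Q(z)$.

Now suppose that $Q(z)=0$ and $\mathrm{Im}\,z_j>0$ for all $j$. Choose $u\ne0$ with $Mu=-u$, and apply the factors of $M$ to $u$ one at a time. Let $u_j$ be the vector on which $M_j$ acts. By (3.4), the form $\langle\cdot,\Theta\,\cdot\rangle$ decreases by $2\,\mathrm{Im}\,z_j|\langle v_j,u_j\rangle|^2$ at that factor. The factors $e^k$ leave it unchanged.

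At the end the form has its initial value, so $\langle v_j,u_j\rangle=0$ for every $j$. But then $Mu=-u$ for *every* value of $z$, and $Q\equiv0$.

**Step 2.** To insert a factor of type (b), first insert $(1+wb(v))(1+w'b(v'))$ with new variables $w,w'$. Then apply $1-\varepsilon\partial_w\partial_{w'}$ and set $w=w'=0$. By Proposition A.1, these operations and the passage to the closure preserve the conclusion. This proves the proposition for null $v_j$, on every finite set $\Lambda$.

**Step 3.** For each non-null $v_j$, add a separate new site to $\Lambda$. Choose $v_j'$ on that site such that $v_j+v_j'$ is null, and apply Step 2 with the sources $b(v_j+v'_j)$.

No other factor acts on the new site. So the terms of $b(v_j+v_j')$ that move a particle to or from it do not contribute to the trace. The term $ic^*(\Theta v_j')c(v_j')$ has normalized trace $\frac i2\langle v_j',\Theta v_j'\rangle=-\frac i2\langle v_j,\Theta v_j\rangle$. Tracing out the new sites therefore gives a positive multiple of $Q$. □

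*Completion of the proof of Theorem 3.1.* The quadratic part of $-H$ is $d\Gamma(k)$ with $k\Theta=-\Theta k$. Indeed, $t$ anticommutes with $\eta$, and $\sigma^{(1)},\sigma^{(3)}$ anticommute with $\sigma^{(2)}$. For the interaction we have
$$\tfrac12-2(n_{x\uparrow}-\tfrac12)(n_{x\downarrow}-\tfrac12)=(n_{x\uparrow}-n_{x\downarrow})^2=-b_x^+b_x^--b_x^-b_x^+. \tag{3.5}$$
So $e^{-sH}\in\mathfrak S$ for $s\ge0$ by (3.3). Since $P(0)=1$, Proposition 3.4 gives (S).

Let $\mathfrak B_X$ consist of the $b(v)$ with $v$ supported in $X$ and $\|v\|\le1$. By polarization, these and the identity span a space that contains all $c^*_{x\sigma}c_{y\sigma'}$ with $x,y\in X$. Hence they generate $\mathfrak A_X$, and fixing a basis of monomials gives (L.1).

Finally, $-\langle b(v);b(v')(s)\rangle$ is a Hermitian form in $v$ for fixed $v'$, and a Hermitian form in $v'$ for fixed $v$. It is nonnegative by Theorem 2.2. On the unit ball, a nonnegative form is bounded by its trace. Use this in both variables, with the basis $\delta_x\otimes\sigma$. By (2.4), the resulting bound is $4G(X,Y;s)$, which proves (L.2). □

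## 4 Heisenberg model

### 4.1 Results

Give each site $x$ a spin of magnitude $S(x)\in\{\frac12,1,\frac32,\dots\}$, and let
$$H=-\sum_{\{x,y\}}J_{xy}\eta_x\eta_y\,\mathbf S_x\cdot\mathbf S_y-\sum_x\big(h_x^{(1)}S^{(1)}_x+h_x^{(3)}S^{(3)}_x\big),\qquad J_{xy}\ge0. \tag{4.1}$$
The coupling is antiferromagnetic between the two sublattices and ferromagnetic within each. The choice $\eta\equiv1$ gives the ferromagnet. Let $\mathfrak A_X$ be the algebra of all operators on the spins in $X$.

**Theorem 4.1.** *The model* (4.1) *satisfies* (S), (L.1) *and* (L.2). *Hence* (2.5) *and* (2.6) *hold for all $\beta\in(0,\infty]$.*

### 4.2 Proof of Theorem 4.1

Take $\mathfrak B_X=\{b_x^\pm:x\in X\}$. These operators generate $\mathfrak A_X$, which gives (L.1). Once (S) is known, (L.2) follows from (2.4).

To prove (S), replace each $x$ by $2S(x)$ fermionic sites, all with sign $\eta_x$. For two distinct fermionic sites $p,q$, put $f_\zeta=\delta_p+\zeta\delta_q$ and
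$$X_{pq}=-\frac14\sum_{\zeta^4=1}\big[b(f_\zeta\otimes{\downarrow})\,b(f_\zeta\otimes{\uparrow})+b(f_\zeta\otimes{\uparrow})\,b(f_\zeta\otimes{\downarrow})\big].$$
Insert (3.2). The sum over $\zeta$ keeps only the terms that conserve the particle number at each site. The first product contributes
$$\sum_{x,y\in\{p,q\}}\eta_x\eta_yS_x^+S_y^-+\eta_p\eta_q\big[n_{p\uparrow}(1-n_{q\downarrow})+n_{q\uparrow}(1-n_{p\downarrow})\big].$$
The second contributes the same expression with $\uparrow$ and $\downarrow$ exchanged. Thus $X_{pq}$ preserves the subspace with one particle at every site, and on that subspace
$$X_{pq}=2+\eta_p\eta_q+4\eta_p\eta_q\,\mathbf S_p\cdot\mathbf S_q. \tag{4.2}$$

By (3.3) and (3.5), the projection onto that subspace,
$$\Pi_1=\lim_{\lambda\to\infty}\exp\Big(\lambda\sum_p\big[(n_{p\uparrow}-n_{p\downarrow})^2-1\big]\Big),$$
belongs to $\mathfrak S$. So does
$$\Pi=\lim_{\lambda\to\infty}\Pi_1\exp\Big(\lambda\sum(X_{pq}-4)\Big),$$
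where the sum runs over the pairs $p,q$ that replace the same site. By (4.2), $\Pi$ projects onto the states that are symmetric within each such group. Its range is the Hilbert space of (4.1).

Write each $\mathbf S_x$ in (4.1) as the sum of its $2S(x)$ fermionic spins. The resulting operator commutes with $\Pi$, and (3.3) and (4.2) give $e^{-sH}\Pi\in\mathfrak S$. Moreover, $b_x^\pm\Pi=2S(x)\,\Pi b_p^\pm\Pi$ for any $p$ that replaces $x$. Apply Proposition 3.4 with each $T_j$ of the form $e^{-sH}\Pi$. This gives (S). □

## 5 Bond order and first-order transitions

### 5.1 Results

Consider either model on $\mathbb Z^d$, with periodic signs, spins and couplings, finite range, and $h^{(1)}=0$. This includes the honeycomb and other periodic lattices.

Let $V$ be a periodic finite-range perturbation of the parameters $t$, $U$, $J$ or $h^{(3)}$, such that $H+\delta V$ is of the form (3.1) or (4.1) for all small $|\delta|$. Its period is arbitrary. For example, $V$ may modulate any hopping amplitude, any $U_x>0$, or any $J_{xy}>0$. Put $M^{(a)}=\sum_x\eta_xS^{(a)}_x$, and on tori $\Lambda$ define
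$$p_\Lambda(\delta,h)=\frac1{\beta|\Lambda|}\log\mathrm{Tr}\,e^{-\beta(H+\delta V-hM^{(1)})},\qquad p=\lim_\Lambda p_\Lambda.$$
At $\beta=\infty$, $p$ is minus the ground-state energy density. The spontaneous staggered magnetization is the right derivative $m_*=\partial_h^+p(0,0)$.

By an *equilibrium state* we mean a periodic state that minimizes the free energy density, or the energy density if $\beta=\infty$. These are the periodic KMS states and the periodic ground states, respectively [BR, AM]. Minus the density of $V$ in such a state lies between the one-sided derivatives $\partial_\delta^\pm p(0,0)$.

**Theorem 5.1.** *For every $d\ge1$ and $\beta\in(0,\infty]$,*
$$\partial_\delta^+p(0,0)-\partial_\delta^-p(0,0)\le C_V\,m_*,$$
*where $C_V$ depends only on $V$ and the largest spin.*

**Corollary 5.2.** *Suppose that $m_*=0$.*

(i) *Each hopping term, each $(n_{x\uparrow}-\frac12)(n_{x\downarrow}-\frac12)$ with $U_x>0$, and each $\mathbf S_x\cdot\mathbf S_y$ with $J_{xy}>0$ has the same expectation in all equilibrium states. In particular, these expectations have every lattice symmetry of $H$.*

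(ii) *Let $\omega$ be a limit of the torus states, and let $\tau_x$ denote the translations in the period lattice of $H$. For all local $A\in\mathfrak A_X$ and $B\in\mathfrak A_Y$, the quantity $|\omega(A\,\tau_xB)-\omega(A)\omega(B)|$ tends to zero in Cesàro mean. Thus no such observable has long-range order in $\omega$.*

**Corollary 5.3.** *For $d\le2$, the free energy of the half-filled bipartite Hubbard model is continuously differentiable in $(\beta,t,U)$ for $0<\beta<\infty$ and $U>0$. So there is no latent heat and no jump of the double occupancy. There is also no spontaneous bond order.*

### 5.2 Proof of Theorem 5.1

Let $\beta<\infty$ and $h>0$. The Hamiltonian $H+\delta V-hM^{(1)}$ is covered by Theorem 3.1 or 4.1. Write $V$ as a sum of local terms and apply (2.5) to each pair of terms. Since $G\ge0$,
$$\partial_\delta^2p_\Lambda=\frac1{|\Lambda|}\int_0^\beta\langle V;V(s)\rangle\,ds\le\frac C{|\Lambda|}\int_0^\beta\langle M^{(2)}M^{(2)}(s)\rangle\,ds.$$
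Here and below, $C$ depends only on $V$ and the largest spin.

Rotations about the third axis leave $H+\delta V$ invariant. So the pressure in a field $hM^{(1)}+h'M^{(2)}$ depends only on $h^2+h'^2$. Differentiating twice in $h'$ at $h'=0$ identifies the last integral, and we obtain
$$\partial_\delta^2p_\Lambda(\delta,h)\le\frac Ch\,\partial_hp_\Lambda(\delta,h). \tag{5.1}$$

The function $p_\Lambda$ is even and convex in $h$, and Lipschitz in $\delta$. Hence, for $|\delta'|\le\delta<h_1$,
$$\partial_hp_\Lambda(\delta',\delta)\le\frac{p_\Lambda(0,h_1)-p_\Lambda(0,0)+C\delta}{h_1-\delta}=:\mu.$$
Integrate (5.1) twice at $h=\delta$. This gives
$$p_\Lambda(\delta,\delta)+p_\Lambda(-\delta,\delta)-2p_\Lambda(0,\delta)\le C\delta\mu.$$
Since $p_\Lambda(\pm\delta,0)\le p_\Lambda(\pm\delta,\delta)$, it follows that
$$\frac{p_\Lambda(\delta,0)+p_\Lambda(-\delta,0)-2p_\Lambda(0,0)}\delta\le C\mu+2\,\frac{p_\Lambda(0,\delta)-p_\Lambda(0,0)}\delta.$$
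This inequality persists at $\beta=\infty$. Let $\Lambda\to\mathbb Z^d$, then $\delta\downarrow0$, then $h_1\downarrow0$. The right side tends to $(C+2)m_*$. □

### 5.3 Proof of Corollaries 5.2 and 5.3

*Corollary 5.2.* For (i), take two equilibrium states. Let $V$ be the sum of the translates of the given term under a lattice of periods common to both states and to $H$. Then apply Theorem 5.1.

For (ii), note that $\omega$ is an equilibrium state, and so are its ergodic components [BR, AM]. Since $m_*=0$, the density of $M^{(2)}$ vanishes in each component. By the ergodic theorem, $|R|^{-2}\sum_{x,y\in R}G_\omega(x,y;0)\to0$ along growing cubes $R$. The function $G_\omega$ is nonnegative and periodic, so $G_\omega(x,\cdot\,;0)$ tends to zero in Cesàro mean for each $x$. Now use (2.5), which passes to $\omega$. □

*Corollary 5.3.* The Mermin–Wagner theorem [MW], in its form for the Hubbard model [Gh, KT], gives $m_*=0$ for $d\le2$ and $\beta<\infty$. The function $\beta p$ is convex in $(\beta t,\beta U)$, and by Theorem 5.1 it has all partial derivatives. A convex function with this property on an open set is continuously differentiable. The last assertion is Corollary 5.2(i). □

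## 6 The spin gap

### 6.1 Results

In this section $\beta=\infty$, all fields vanish, and $\Lambda$ is finite. Define the *spin gap*
$$\gamma=\min\{E\ge0:\ P_E\,S_x^{(2)}P_0\ne0\text{ for some }x\}.$$
Thus $\gamma$ is the exponential rate of decay of $\max_xG(x,x;s)$ as $s\to\infty$.

**Theorem 6.1.** *Consider* (3.1) *or* (4.1). *If $\gamma>0$, then the ground state is unique, and the gap above it equals $\gamma$. For the Hubbard model, the gap is taken at the particle number of the ground state.*

*Conversely, if the ground state is unique, then $\gamma>0$ and the first excited level contains a multiplet of total spin one.*

Next let $\Lambda=\mathbb Z/N\mathbb Z$ with edges $\{x,x+L^i\}$, $0\le i<d$, where $N$ is even, $L\ge3$ is odd, and $N>2L^{d-1}$. This *helical torus* is a quotient of $\mathbb Z^d$, and it is bipartite with $\eta_x=(-1)^x$. For $d=1$ it is the ordinary ring. For $d\ge2$ it converges locally to $\mathbb Z^d$ as $L\to\infty$ with $N\ge L^d$.

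On this graph consider either of two models:

- the Hubbard model with constant real hopping $t$ and constant $U\ge0$;
- the Heisenberg antiferromagnet with constant $J>0$ and constant spin $S\in\{\frac12,\frac32,\dots\}$.

Let $\mathrm{dist}(\xi,\xi')$ be the larger of the graph distance and the time difference. For integers $r\ge1$, put
$$g(r)=\max\{G(\xi,\xi'):\ r\le\mathrm{dist}(\xi,\xi')\le r+1\}.$$

**Theorem 6.2.** *There are constants $C,c>0$, depending only on $(d,t)$ or $(d,J,S)$, such that*
$$\gamma\le C\,L^{2d-2}/N,\qquad g(r)\ge c\,r^{-2d}\quad\text{whenever }(r+1)\gamma<1.$$

In particular, as $N/L^{2d-2}\to\infty$, the spin gap closes and the lower bound on $g(r)$ holds for every fixed $r$.

**Theorem 6.3 (Half-integer chains).** *Let $H=J\sum_x\mathbf S_x\cdot\mathbf S_{x+1}$ with $J>0$ and $S\in\{\frac12,\frac32,\frac52,\dots\}$.*

(i) *On a ring of even length $N\ge4$, the first excited level contains a triplet. It lies at most $4\pi^2JS^2/N$ above the ground state.*

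(ii) *In every periodic ground state on $\mathbb Z$, the expectation of $\mathbf S_x\cdot\mathbf S_{x+1}$ is independent of $x$.*

(iii) *Every limit $\omega$ of the ground states of even rings is weakly mixing, and*
$$\sum_x|x|\,|\omega(\mathbf S_0\cdot\mathbf S_x)|=\infty.$$

### 6.2 Proof of Theorem 6.1

Apply (2.5) with $X=Y=\Lambda$. For every $A\in\mathfrak A_\Lambda$,
$$\frac1{\mathrm{Tr}P_0}\sum_Ee^{-sE}\,\big\|P_E(A-\langle A\rangle)P_0\big\|_{\mathrm{HS}}^2=\langle A^*;A(s)\rangle\le C_{\Lambda,A}\,e^{-\gamma s}\qquad(s\ge0).$$
Hence $P_E(A-\langle A\rangle)P_0=0$ for all $E<\gamma$.

Suppose $\gamma>0$. Let $\psi$ be a normalized ground state, of definite particle number in the Hubbard case. The choice $A=|\psi\rangle\langle\psi|$ gives $|\psi\rangle\langle\psi|=\langle A\rangle P_0$, so the ground state is unique. Let $\varphi$ be an excited eigenvector with the same particle number. The choice $A=|\varphi\rangle\langle\psi|$ shows that its excitation energy is at least $\gamma$. The value $\gamma$ is attained, by its definition.

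Conversely, a unique ground state $\psi$ is a singlet. So $S_x^{(2)}\psi$ has total spin one, and $\gamma>0$. Some $P_\gamma S_x^{(2)}\psi$ is nonzero, and it belongs to a triplet in the first excited level. □

### 6.3 Proof of Theorem 6.2

*The bound on $\gamma$.* We use the twist of [LSM, AL, YOA]. We may assume $\gamma>0$. By Theorem 6.1 the ground state $\psi$ is unique, so it is a singlet and an eigenvector of the translation $\tau$. In the Hubbard case, hole–particle symmetry and uniqueness show that $\psi$ has $N$ particles.

Put $q_x=n_{x\uparrow}$ or $q_x=S_x^{(3)}+S$. These operators have integer spectrum, and $\sum_xq_x\psi=\nu N\psi$ with $\nu\in\mathbb Z+\frac12$. The unitary
$$W=\exp\Big(\frac{2\pi i}N\sum_{x=0}^{N-1}x\,q_x\Big)$$
satisfies $\tau W\tau^{-1}=W\exp(-2\pi i\sum_xq_x/N)$. So the translation eigenvalues of $W\psi$ and $W^*\psi$ are opposite to that of $\psi$. Both vectors are therefore orthogonal to $\psi$, and Theorem 6.1 gives
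$$2\gamma\le\langle\psi,(W^*HW+WHW^*-2H)\psi\rangle.$$
In this operator, the part of an edge term of step $a$ that transfers a unit of $q$ is multiplied by $2\cos(2\pi a/N)-2$. All other terms cancel. Summing over the edges gives $\gamma\le CN(L^{d-1}/N)^2$.

For the Heisenberg chain, the transferring part of an edge term has norm at most $2JS^2$. Therefore
$$\gamma\le4\pi^2JS^2/N. \tag{6.1}$$

*The bound on $g(r)$.* We derive an inequality of Simon's type [Si2] from a local Ward identity, a method due to Aizenman and Simon [AS].

Let $\xi=(x,s)$ and $\xi'=(x',s')$ satisfy $\mathrm{dist}(\xi,\xi')>r$. Let $R$ be the graph ball of radius $r$ around $x$, and put
$$Q=\sum_{w\in R}S_w^{(3)},\qquad f(u)=\langle\mathcal T\,b_x^+(s)\,b_{x'}^-(s')\,Q(u)\rangle.$$
Rotation invariance gives $-\langle\mathcal Tb_x^+(s)b_{x'}^-(s')\rangle=2G(\xi,\xi')$. Since $[Q,b_x^+]=b_x^+$, the function $f$ jumps by $2G(\xi,\xi')$ at $u=s$. It has no other jump in $[s-r,s+r]$, because $x'\notin R$ or $|s'-s|>r$. Thus
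$$2G(\xi,\xi')=f(s+r)-f(s-r)-\int_{s-r}^{s+r}\langle\mathcal T\,b_x^+(s)\,b_{x'}^-(s')\,[Q,H](u)\rangle\,du.$$

The operator $Q$ is a sum of at most $Cr^d$ one-site terms. The commutator $[Q,H]$ is a sum of at most $Cr^{d-1}$ two-site terms, one for each edge leaving $R$. The norms of all these terms are bounded independently of $U$, and their expectations vanish by rotation invariance.

Apply (2.6) to each term. The points $\zeta$ that occur satisfy $r\le\mathrm{dist}(\xi,\zeta)\le r+1$. Let $g'$ be the maximum of $G(\zeta,\xi')$ over such $\zeta$. Then
$$G(\xi,\xi')\le Cr^d\Big(\sqrt{G(\xi,\xi')\,g(r)\,g'}+g(r)\,g'\Big).$$
Solving this quadratic inequality gives
$$G(\xi,\xi')\le C_1r^{2d}\,g(r)\,g'. \tag{6.2}$$

Suppose that $C_1r^{2d}g(r)\le e^{-1}$. Each application of (6.2) gains a factor $e^{-1}$ and reduces the distance by at most $r+1$. Iterating yields $G(x,x;s)\le Ce^{-s/(r+1)}$, so $\gamma\ge1/(r+1)$. Hence $(r+1)\gamma<1$ implies $g(r)>(eC_1)^{-1}r^{-2d}$. □

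### 6.4 Proof of Theorem 6.3

We use three known facts about this chain. They hold for every spin.

- The ground state on an even ring is unique [LM].
- The spontaneous staggered magnetization at zero temperature vanishes, that is, $m_*=0$ ([Sh]; see also [Ta, Chapter 4]).
- On even rings, the structure factor $\sum_xe^{ikx}\langle S_0^{(3)}S_x^{(3)}\rangle$ is at most $C|k|$ for $|k|\le\pi/2$, uniformly in $N$. This is the ground-state infrared bound [KLS, Sh].

Part (i) follows from the first fact, Theorem 6.1 and (6.1). Part (ii) follows from the second fact and Corollary 5.2(i). Corollary 5.2(ii) shows that $\omega$ is weakly mixing under translation by two sites, and hence under translation by one site.

For the divergence we use the argument of [AN, AGL]. Let $K(x)=\omega(S_0^{(3)}S_x^{(3)})=\frac13\omega(\mathbf S_0\cdot\mathbf S_x)$, and suppose that $\sum_x|x||K(x)|<\infty$. The Fourier transform of $K$ is then continuous, so the third fact gives $\sum_xK(x)=0$. For every interval $I$ it follows that
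$$\omega\Big(\big(\textstyle\sum_{x\in I}S_x^{(3)}\big)^2\Big)=-\sum_{x\in I,\,y\notin I}K(x-y)\le\sum_x|x||K(x)|.$$

Regard $(S_x^{(3)})_{x\in\mathbb Z}$ as a stationary process with shift $\tau$. Its partial sums are bounded in $L^2$. A weak limit point of their Cesàro means provides a real $\phi\in L^2$ with $S_0^{(3)}=\phi-\phi\circ\tau$. Since $S_0^{(3)}\in\mathbb Z+\frac12$,
$$e^{2\pi i\phi}\circ\tau=-e^{2\pi i\phi}.$$
So $e^{2\pi i\phi}$ is a nonconstant function invariant under $\tau^2$. This contradicts weak mixing. □

## 7 Concluding remarks

In both models, condition (S) makes the staggered spin correlation the slowest-decaying correlation among gauge-invariant observables. Once bond correlations are controlled by spin correlations, the alternatives left by Lieb–Schultz–Mattis arguments can be decided. The absence of frustration is essential: the Majumdar–Ghosh chain is a valence-bond solid with no Néel order.

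We have not proved the following.

- We do not prove that Néel order occurs in the Hubbard model.
- When $m_*>0$, Theorem 5.1 bounds bond order and latent heat but does not exclude them.
- When $m_*=0$, we show that all equilibrium states agree on the terms of the Hamiltonian. We do not show that they agree on all observables.
- For half-integer chains, the spin correlation is expected to decay like $1/|x|$ up to a logarithm. Theorems 6.2 and 6.3 reach only the threshold $|x|^{-2}$. In Theorem 6.2 this exponent cannot be improved uniformly in $U$, because the free chain attains it.

## Appendix A. Stable polynomials

Let $\mathscr P$ be the class of real polynomials that are stable or identically zero.

**Proposition A.1** [LS, Wa]. *The class $\mathscr P$ is preserved by each of the following operations:*

(i) *giving one variable a real value;*

(ii) *taking coefficientwise limits with bounded degree;*

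(iii) *applying $1-\varepsilon\,\partial_i\partial_j$ with $\varepsilon\ge0$.*

Parts (i) and (ii) follow from Hurwitz's theorem. Part (iii) is a case of the Lieb–Sokal lemma, which says that $Q(-\partial)P\in\mathscr P$ whenever $P,Q\in\mathscr P$. Here $Q=1-\varepsilon z_iz_j$.

**Proposition A.2** [Br]. *If $P\in\mathscr P$ has degree at most one in each variable, then $\partial_iP\,\partial_jP-P\,\partial_i\partial_jP\ge0$ on $\mathbb R^n$.*

*Proof.* Give the other variables real values. We obtain $a+bz_i+cz_j+dz_iz_j\in\mathscr P$, and the expression in question equals $bc-ad$. If $bc-ad<0$, then $z_j=-(a+bz_i)/(c+dz_i)$ maps the upper half-plane into itself. This produces a zero with both variables in the upper half-plane, a contradiction. □
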